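\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\renewcommand{\b}[1]{\boldsymbol{\mathrm{#1}}}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cS}{\mathcal S}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\dd}{\mathrm d}
\newcommand{\e}{\mathrm e}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\dist}{dist}

\title{\bf\Large Edge statistics of supercritical Erd\H{o}s-R\'enyi digraphs}
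\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the adjacency matrix of the directed Erd\H{o}s-R\'enyi graph with $N$ vertices, edge probability $p\le 1/2$ and mean degree $d=Np$. We prove that its correlation functions at the spectral edge converge to those of the real Ginibre ensemble whenever $d\to\infty$, however slowly. This was known for $d\ge N^\tau$.

The condition $d\to\infty$ cannot be dropped, and we find the limit for every fixed $d>1$. It is the Ginibre edge process, dilated by $\sqrt{d/(d-1)}$ and shifted radially by an independent Gaussian variable. The shift is the fluctuation of the square root of the Perron eigenvalue. We also locate the second largest eigenvalue modulus up to a relative error $N^{-1/2+o(1)}$ for all $d$ bounded away from $1$ from above.
\end{abstract}

\section{Introduction}

Let $A\in\{0,1\}^{N\times N}$ have independent Bernoulli entries of mean $p\le1/2$, and put $d=Np$. This is the adjacency matrix of the Erd\H{o}s-R\'enyi digraph. We order its eigenvalues so that $\lambda_1\ge|\lambda_2|\ge\dots\ge|\lambda_N|$, and write
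\[
\widetilde\lambda_i=\lambda_i/\sqrt{d(1-p)}\,.
\]
If $d\to\infty$, the $\widetilde\lambda_i$ obey the circular law \cite{RT}. For fixed $d$ the empirical measure has a different limit \cite{SSS}. For fixed $d>1$ one has $\lambda_1\to d$ and $|\lambda_2|\le\sqrt d+o(1)$ \cite{BCN,Coste}, and Coste and Zhu \cite{CZ} recently proved that $|\lambda_2|\to\sqrt d$.

Much less is known on the scale $N^{-1/2}$ of individual eigenvalues. Edge universality for dense matrices with independent entries is due to Cipolloni, Erd\H{o}s and Schr\"oder \cite{CES}. He \cite{He} proved it for $A$ when $d\ge N^\tau$ for some fixed $\tau>0$, together with $|\widetilde\lambda_2|=1+O(N^{-1/2+o(1)})$. Bulk universality for sparse complex matrices was obtained in \cite{Osman}. For smaller degrees there are results on eigenvector delocalization \cite{AT,HeK}, and on moments of characteristic polynomials in a weighted model \cite{AS}. We know of no earlier result on the local eigenvalue statistics of $A$ for $d=N^{o(1)}$. Here we determine the edge statistics for all $d\ge1+\tau$.

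Let $\mu_1,\dots,\mu_n$ be the eigenvalues of an $n\times n$ Ginibre matrix over $\F=\R$ or $\C$, with entries of variance $1/n$ and $n$ even. The point process $\{\sqrt n(\mu_i-1)\}$ converges in distribution to a limit $\Xi^\F$; see \cite{BS}. For $w$ in the closed upper half of the unit circle, let $\Xi_w$ be independent point processes, distributed as $\Xi^\R$ if $w=\pm1$ and as $\Xi^\C$ otherwise. Let $\Xi_{\bar w}$ be the complex conjugate of $\Xi_w$. Then $w\,\Xi_w$ is the scaling limit of the real Ginibre ensemble at $w$. We write $\mathrm p_{\b w}$ for the limiting $k$-point correlation measure of that ensemble at $\b w=(w_1,\dots,w_k)$. Our first result removes the polynomial growth condition from \cite[Theorem 1.1]{He}.

\begin{theorem}\label{thm1}
Assume $p\le1/2$ and $d\to\infty$. Fix $k\ge1$ and $w_1,\dots,w_k$ on the unit circle. For every smooth compactly supported $f:\C^k\to\C$,
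\[
\lim_{N\to\infty}\E\sum_{i_1,\dots,i_k\ \mathrm{distinct}}f\big(\sqrt N(\widetilde\lambda_{i_1}-w_1),\dots,\sqrt N(\widetilde\lambda_{i_k}-w_k)\big)=\int f\,\dd\mathrm p_{\b w}\,.
\]
\end{theorem}

For bounded degree the Ginibre process is still present, but both its position and its scale change. Put
\[
N_d=N(1-1/d)\,.
\]

\begin{theorem}\label{thm2}
Fix $d>1$ and let $p=d/N$. Jointly for any finitely many $w$ on the unit circle,
\[
\Big\{\sqrt{N_d}\Big(\frac{\lambda_i}{w\sqrt{\lambda_1}}-1\Big)\Big\}_{i}\longrightarrow\Xi_w\,,\qquad
\sqrt{N_d}\Big(\sqrt{\lambda_1/d}-1\Big)\longrightarrow\chi
\]
in distribution, where point processes carry the vague topology. Here $\chi\sim\mathcal N(0,\frac1{4d})$ is independent of the processes $\Xi_w$.
\end{theorem}

In the normalization of Theorem \ref{thm1} the limit for fixed $d$ is therefore
\[
\{\sqrt N(\bar w\widetilde\lambda_i-1)\}_i\longrightarrow\sqrt{\tfrac d{d-1}}\,(\Xi_w+\chi)\,.
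\]
For non-real $w$, its intensity far inside the disc tends to $\frac{d-1}{\pi d}$ rather than $\frac1\pi$. So the conclusion of Theorem \ref{thm1} is false for every fixed $d>1$. For undirected graphs, a random shift of the edge dominates the Tracy-Widom fluctuation as soon as $N^\tau\le d\le N^{1/3-\tau}$ \cite{HLY,HK}. For digraphs a random shift also exists, but it reaches the microscopic scale only at bounded degree.

Our last result makes the limit of \cite{BCN,Coste,CZ} quantitative, with the optimal exponent.

\begin{theorem}\label{thm3}
Fix $\tau,\eps>0$ and assume $1+\tau\le d\le N/2$. With probability tending to one, $\big||\widetilde\lambda_2|-1\big|\le N^{-1/2+\eps}$.
\end{theorem}

\begin{remark}
We do not treat the barely supercritical case $d\to1$. Nor do we identify the limit law of $|\lambda_2|$, which is Gumbel for the spectral radius of dense complex matrices \cite{CEX}. For fixed $d$ we prove convergence in distribution and make no claim about correlation functions.
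\end{remark}

\subsection{Proof outline and new ideas}

The proof follows the general three-step pattern of \cite{ESY}: a priori estimates, a Gaussian component, and comparison. It uses neither Girko's formula nor a bound on the least singular value. The only Green function that appears is the ordinary one, outside the spectrum.

\subsubsection*{Two numbers describe the edge}
We add the edges one at a time. Henheik and Knowles \cite{HeK} introduced this Bernoulli flow to prove local laws for $d\gg(\log N)^2$. We run it at a fixed point $z$ outside the spectrum, where it can be controlled even for bounded $d$. The price is the exclusion of locally dense subgraphs, as in \cite{BLM}. We stop when the mean degree is $d-t$, with $t=N^{-1/2+\eps}$. At that time the Green function $G$ satisfies, for $|z|^2=d$,
\[
\frac1N\tr GG^*\approx\frac1{t-(\lambda_1-d)}\,,\qquad\frac1N\tr(GG^*)^2\approx\frac{d^2}{t^4}\cdot\frac d{d-1}\,.
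\]
The first formula gives the position of the edge and the second its scale.

\subsubsection*{The last edges act like a Gaussian matrix}
Let $X$ be the centered matrix of the remaining edges. Up to a negligible rank-one term, the eigenvalues near the edge are the zeros of $\det(1-G(z)X)$. The second moment of such a determinant depends only on the variance of the entries, a fact exploited for the characteristic polynomial in \cite{BCG,Coste}. We use it to replace $G$ by a matrix of small rank. Only a few linear statistics of $X$ then matter, and they are Gaussian by the central limit theorem.

\subsubsection*{A Hessenberg coupling}
It remains to study $\det(1-K(\zeta)W)$, with $W$ Gaussian and $K(\zeta)$ deterministic. Deformed Ginibre matrices are usually analysed through exact formulas \cite{LZ,MO}. We use instead the Hessenberg reduction, which was applied to the Ginibre ensemble itself in \cite{KV,TV}. We show that a small corner of the Hessenberg matrix determines the zeros near the edge. To leading order, this corner depends on $K$ only through $\tr KK^*$ and $\tr(KK^*)^2$. The argument treats real and complex $W$ together.

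\subsection*{Organization}
Section \ref{sec2} collects the tools. Section \ref{sec3} studies the Green function along the flow. Section \ref{sec4}, which is independent of Section \ref{sec3}, treats the Gaussian model. The theorems are proved in Section \ref{sec5}.

\subsection*{Conventions}
Constants $c,C>0$ may depend on $\tau$. We write $x\lesssim y$ for $x\le N^{o(1)}y$. An event holds \emph{with very high probability} if its complement has probability $O_D(N^{-D})$ for every $D$. The operator norm is $\|\cdot\|$, and $\|\cdot\|_2$, $\|\cdot\|_4$ are Schatten norms. The singular values of $Q$ are $\sigma_1(Q)\ge\sigma_2(Q)\ge\cdots$. A standard Gaussian over $\F$ has $\E|\xi|^2=1$, and is rotation invariant if $\F=\C$.

\section{Notations and preliminaries}\label{sec2}

After passing to a subsequence, either $d\ge N^{\tau'}$ for some fixed $\tau'>0$, or $d=N^{o(1)}$. In the first case Theorems \ref{thm1} and \ref{thm3} are contained in \cite[Theorems 1.1 and 1.2]{He}. From now on we assume
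\[
1+\tau\le d=N^{o(1)}\,.
\]
Fix $0<\eps\le10^{-4}$ and $0<\eps_0\le\eps/1000$, and set
\[
t=N^{-1/2+\eps},\qquad s_0=d-t,\qquad\gamma=N^{\eps_0},\qquad\phi=N^{-1/400}.
\]
Let $\b e_1,\dots,\b e_N$ be the standard basis and $\b e=\b e_0=N^{-1/2}(1,\dots,1)^*$.

Write $e_k(\cdot)$ for the $k$th elementary symmetric function of the eigenvalues. For $Q\in\C^{N\times N}$ define
\[
\cZ(Q)=\sum_{k\ge0}k!\,e_k(QQ^*)=\int_0^\infty\e^{-y}\det(1+yQQ^*)\,\dd y\,.
\]

\begin{lemma}\label{lemZ}
(i) If $X$ has independent centered entries with $\E|X_{ab}|^2=1$, then $\E|\det(1-QX)|^2=\cZ(Q)$.

(ii) If $\delta\ge0$ and $N|a|^2\le1+\delta$, then $\cZ(aI)\le(N+1)\e^{N\delta^2+1}$.

(iii) Let $n$ be large and $1\le x\le\log n$. If $\|Q\|_2^2\le1+x/\sqrt n$, $\|Q\|_4^4\ge1/(2n)$ and $\|Q\|\le n^{-1/3}$, then $\cZ(Q)\le C\sqrt n\,\e^{Cx^2}$.
\end{lemma}

\begin{proof}
(i) Expand the determinant by Cauchy-Binet. Distinct minors of $X$ are orthogonal in $L^2$, and those of order $k$ have second moment $k!$.

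(ii) The $k$th term of the sum is at most $\exp(k\delta-k(k-1)/2N)$.

(iii) Since $\log(1+u)\le u-\frac{u^2}{2(1+u)}$, the integrand is at most $\exp\big(\frac{xy}{\sqrt n}-\frac{y^2}{4n(1+yn^{-2/3})}\big)$. Split the integral at $y=n^{2/3}$.
\end{proof}

We use the following standard results.

\begin{lemma}\label{lemtools}
(i) (Minimum modulus, \cite[Ch.~I, Theorem 11]{Levin}.) For $r\in(0,1)$ there is $C_r$ with the following property. Let $f$ be holomorphic on $|\zeta|\le12R$, with $\sup|f|\le b$ and $|f(0)|\ge1/b$ for some $b\ge2$. Then $|f|\ge b^{-C_r}$ on $|\zeta|\le2R$, outside finitely many open discs of total radius at most $rR$.

(ii) (Yurinskii's coupling, \cite[Ch.~10, Theorem 10]{Pollard}.) Let $Y_i$ be independent centered vectors in $\R^k$, let $\delta>0$, and put $b=k\delta^{-3}\sum_i\E\|Y_i\|^3$. There is a centered Gaussian vector $Y$ with the covariance of $\sum_iY_i$ such that $\P(\|\sum_iY_i-Y\|>3\delta)\le Cb(1+|\log b|/k)$.

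(iii) (Hanson-Wright inequality and a net.) If $\mathsf G$ is an $N\times m$ standard Gaussian matrix and $Q$ is deterministic, then with probability at least $1-C\e^{-m}$,
\[
\|\mathsf G^*Q\mathsf G-(\tr Q)I\|\le C(\sqrt m\|Q\|_2+m\|Q\|)\,.
\]

(iv) (Freedman's inequality.) A real martingale started at $0$, with predictable quadratic variation at most $V$ and jumps at most $b$, leaves $(-x,x)$ with probability at most $2\exp(-x^2/(2V+2bx))$.
\end{lemma}

Two facts about a random holomorphic function $f$ will be used often. If $\E|f(\sigma)|^2\le b^2$ for $|\sigma|\le\varrho$, with $\varrho\ge1$, then the Schwarz lemma gives
\begin{equation}\label{schwarz}
\big(\E|f(1)-f(0)|^2\big)^{1/2}\le2b/\varrho\,.
\end{equation}
By the sub-mean value property,
\begin{equation}\label{submean}
\E\sup_{|\zeta|\le R}|f(\zeta)|^2\le4\sup_{|\zeta|\le2R}\E|f(\zeta)|^2\,.
\end{equation}

\section{The Green function outside the spectrum}\label{sec3}

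The main results of this section are Proposition \ref{propflow}, which gives a priori bounds, and Proposition \ref{propsharp}, which gives the position and the scale of the edge. Lemmas \ref{lemdet} and \ref{lemoverlap} prepare the Gaussian replacement of Section \ref{sec5}.

\subsection{The Bernoulli flow}
Let $U_{ab}$, $1\le a,b\le N$, be independent and uniform on $[0,N]$. Put
\[
A_s=(\b 1(U_{ab}\le s))_{a,b}\,,\qquad B_s=A_s-s\,\b e\b e^*\,.
\]
Then $B_s$ is centered and we may take $A=A_d$. Each absent edge appears at rate $1/(N-s)$.

Let $L=\lfloor\frac1{100}\log_dN\rfloor$, and let $\dist$ be the directed graph distance. Call a digraph \emph{tame} if the following holds for all $\ell\le2L$:
\begin{itemize}
\item there are at most $2d^{\ell/8}$ walks of length $\ell$ from any vertex to any vertex;
\item every in-ball and out-ball of radius $\ell$ has at most $d^\ell\log^2N$ vertices.
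\end{itemize}
Subgraphs of tame graphs are tame. A pair $(a,b)$ is \emph{admissible} at time $s$ if it is not an edge of $A_s$ and adding it gives a tame graph. The set $\cS=\cS_s$ of inadmissible pairs increases with $s$. Let $\Omega$ be the event that $A_d$ is tame and at most $NL$ of its non-edges are inadmissible. On $\Omega$ we have $|\cS_s|\le Nd\log^3N$ for all $s\le d$.

\begin{lemma}\label{lemtame}
We have $\P(\Omega)\ge1-N^{-1/2}$, and $\Omega$ holds with very high probability if $d\to\infty$. With probability at least $1-N^{-1/3}$, the in- and out-explorations of $A_d$ to depth $L$ are trees for all but $\sqrt N$ starting vertices.
\end{lemma}

\begin{proof}
Put $d'=d+1/L$. Given an outcome of $A_d$ outside $\Omega$, the graph $A_{d'}$ fails to be tame with probability at least $1/2$. So it suffices to bound the probability that $A_{d'}$ is not tame.

Balls are dominated by a Galton-Watson process $Z_\ell$ with binomial offspring of mean $d'$. Iterating $\E[\e^{xZ_{\ell+1}}|Z_\ell]\le\exp(d'(\e^x-1)Z_\ell)$ gives $\E\exp(cZ_\ell/d'^\ell)\le2$ for all $\ell$. Hence the bound on balls holds with very high probability.

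Now explore from a vertex to depth $2L$. Given a breadth-first tree with $\lesssim N^{1/50}$ vertices, the exploration meets at least $k$ further edges with probability $\lesssim N^{-24k/25}$. A walk from the root with a given endpoint is determined by the sequence of further edges that it uses. If there is at most one further edge, at most two such sequences give the same length. The case $k=2$ and a union bound prove the first claim.

If there are at most $k$ further edges, the number of such walks of length $\ell$ is at most $(k+1)^\ell$. This is at most $d^{\ell/8}$ for large $d$, which proves the second claim. The last claim follows from the case $k=1$ and Markov's inequality.
\end{proof}

We \emph{freeze} the flow when an inadmissible edge is about to appear, without adding that edge, or when $|\cS_s|$ exceeds $Nd\log^3N$. On $\Omega$ this does not happen before time $d$. For a function $f$ of $(s,A_s)$, let $\Delta f$ be its change when the admissible edge $(a,b)$ is added. Put
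\[
\Av(\cdot)=\frac1{N-s}\sum_{(a,b)\notin\cS}(\cdot)\,,\qquad\cL f=\partial_sf+\Av\Delta f\,.
\]
Until freezing, $f-\int\cL f\,\dd s$ is a martingale whose predictable quadratic variation has rate $\Av|\Delta f|^2$.

Call a deterministic rate $\alpha_s\ge0$ \emph{negligible} if its time integral is $o(\log N)$. Suppose that $f\ge0$ satisfies $\cL f\le\alpha f+\beta$ before a stopping time $\mathfrak s$, with $\alpha$ negligible and $\beta\ge0$ deterministic. Then Gronwall's argument gives
\begin{equation}\label{gron}
\E f_{\mathfrak s}\lesssim f_0+\int\beta\,\dd s\,.
\end{equation}

\subsection{A priori estimates}
We work with $\theta=|z|^2-s$ in the domain
\[
\b D=\{(z,s):\ \sqrt{d-t}\le|z|\le d\log^3N,\ \ 0\le s\le d,\ \ \theta\ge t/4\}\,.
\]
There $\theta\lesssim1$ and $N^{-1/2}\theta^{-1}\le4N^{-\eps}$. Define
\[
G=G(z)=(z-B_s)^{-1},\qquad T=\sum_{\ell<L}z^{-\ell-1}A_s^\ell\,.
\]
The indices $a,b$ run over $1,\dots,N$, and in this subsection $i,j$ run over $0,\dots,N$. We write $G_{ij}=\b e_i^*G\b e_j$, but by convention $T_{00}=1/z$ and $T_{0a}=T_{a0}=0$. Set
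\[
u_i=(GG^*)_{ii}\,,\quad v_i=(G^*G)_{ii}\,,\quad S_k=\tr(GG^*)^k,\quad g(z,z')=\frac1N\tr G(z)^*G(z')\,.
\]

In a tame graph $|T_{ab}|\le Cd^{-3\dist(a,b)/8}$, and $T_{ab}=0$ if $\dist(a,b)\ge L$. Hence
\begin{equation}\label{Trows}
\sum_b|T_{ab}|^4\le C\log^2N\,,\qquad\sum_b|T_{ab}|^2\lesssim\phi^{-1},
\end{equation}
and likewise for columns.

Let $A^+$ and $T^+$ be the matrices after an admissible edge $(a,b)$ is added. Evaluating $T(z-A_s)T^+$ in two ways gives
\[
T^+-T=T\b e_a\b e_b^*T^++z^{-L}\big(A_s^LT^+-T(A^+)^L\big)\,.
\]
The entries of the last term are $O(d^{-3L/8})=O(\phi_0)$, where $\phi_0=N^{-1/300}$. The $(b,a)$ entry reads $(1+T^+_{ba})(1-T_{ba})=1+o(1)$, and $T^+_{ba}$ is bounded. It follows that
\begin{equation}\label{Tjump}
|1-T_{ba}|\ge c\,,\qquad\Delta T_{ij}=\frac{T_{ia}T_{bj}}{1-T_{ba}}+O\big(\phi_0\,\b 1(\dist(i,a)<L,\ \dist(b,j)<L)\big)\,.
\end{equation}
The indicator is understood to vanish if $i=0$ or $j=0$.

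\begin{proposition}\label{propflow}
On $\Omega$, the following holds with very high probability. For all $(z,s),(z',s)\in\b D$ the matrix $z-B_s$ is invertible, and
\begin{enumerate}
\item[(a)] $|g(z,z')-(\bar zz'-s)^{-1}|<\gamma^3N^{-1/2}\min(\theta,\theta')^{-2}$, where $\theta'=|z'|^2-s$;
\item[(b)] $u_i,v_i<\gamma/\theta$;
\item[(c)] $S_2<\gamma^3N\theta^{-4}$;
\item[(d)] $\|G\|<\gamma^2\theta^{-3/2}$;
\item[(e)] $|G_{ij}-T_{ij}|<\phi$.
\end{enumerate}
\end{proposition}

\begin{proof}
Fix $z,z'$. The bounds hold at $s=0$. Let $\mathfrak s$ be the first time at which the flow freezes, or we leave $\b D$, or one of the bounds fails for $z$, for $z'$, or for a pair formed from them. We show that with very high probability each bound holds up to and including time $\mathfrak s$, with a factor $1/2$ to spare. An $N^{-10}$-net in $z,z'$, together with (d), then gives the proposition.

\emph{Step 0. Bounds before time $\mathfrak s$.} By (a) we have $\|G\|_2^2\le2N/\theta$. By (e) and \eqref{Tjump}, the entries $G_{ij}$ are bounded, and so is $\kappa=(1-G_{ba})^{-1}$ on admissible pairs. Thus $z-B_s$ stays invertible, and
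\begin{equation}\label{Gjump}
\Delta G=\kappa\,G\b e_a\b e_b^*G\,,\qquad\cL G=G\Phi G\,,\qquad\Phi_{ab}=\frac{\kappa\,\b 1((a,b)\notin\cS)}{N-s}-\frac1N\,.
\end{equation}
Since $\kappa=1+G_{ba}+O(|G_{ba}|^2)$ and $|\cS|\lesssim N$,
\begin{equation}\label{Phi}
N\Phi_{ab}=G_{ba}+O\big(|G_{ba}|^2+\b 1((a,b)\in\cS)+d/N\big)\,,\qquad\|\Phi\|_2\lesssim(N\theta)^{-1/2}.
\end{equation}
By (b), the factor $|\kappa|^2$ is harmless on average. For each $a$, and symmetrically for each $b$,
\begin{equation}\label{kappa}
\frac1N\sum_{b:(a,b)\notin\cS}\big||\kappa|^2-1\big|\,u_b\le\frac{C\gamma}{N\theta}\sum_b|G_{ba}|\le C\gamma^{3/2}N^{-1/2}\theta^{-3/2}.
\end{equation}
Finally, (e) and \eqref{Trows} give, for fixed $k\ge1000$,
\begin{equation}\label{rowsG}
\sum_a|G_{ia}|^4\le C\log^2N+C\phi^2u_i\,,\qquad
\frac1N\sum_{i,j}\big(|G_{ij}|^k+|T_{ij}|^k\big)\le C_k\min(\theta^{-1},\log^2N)\,.
\end{equation}
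The bound by $\theta^{-1}$ comes from $|G_{ij}|^k\le C_k|G_{ij}|^2$ and $|T_{ij}|\le|G_{ij}|+\phi$. The right-hand side of the second inequality is a negligible rate, and so is $\gamma^{-1}\theta^{-1}$.

\emph{Step 1. Proof of (e).} Let $F=G-T$. By \eqref{Tjump} and \eqref{Gjump},
\[
|\Delta F_{ij}|\le C\big(|F_{ia}G_{bj}|+|T_{ia}F_{bj}|+|T_{ia}T_{bj}F_{ba}|\big)+\text{the error term in \eqref{Tjump}}\,.
\]
So \eqref{Trows} and \eqref{rowsG} give, for $f=N^2\phi_0^k+\sum_{ij}|F_{ij}|^k$,
\[
\Av\sum_{ij}|\Delta F_{ij}|^k\le\alpha f
\]
with $\alpha$ negligible. For given $i,j$, only $\lesssim N^{1/50}$ pairs $(a,b)$ change $T_{ij}$. Hence
\[
|\cL F_{ij}|\lesssim\gamma N^{-1/2}\theta^{-3/2}\,,\qquad\Av|\Delta F_{ij}|^2\lesssim\gamma^2N^{-1}\theta^{-2}+N^{-1/2}.
\]
Both bounds have time integral at most $N^{-1/5}$, so they remain negligible after division by $\phi_0^2$. Now use
\begin{equation}\label{power}
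\cL|x|^k\le k|x|^{k-2}\re(\bar x\,\cL x)+C_k\Av\big(|x|^{k-2}|\Delta x|^2+|\Delta x|^k\big)
\end{equation}
and $|x|^{k-l}\le\phi_0^{-l}(|x|^k+\phi_0^k)$ for $l=1,2$. We get $\cL f\le\alpha f$ with $\alpha$ negligible. By \eqref{gron}, $\E f_{\mathfrak s}\lesssim N^2\phi_0^k$. Since $k$ is arbitrary, (e) follows from Markov's inequality.

\emph{Step 2. Proof of (b).} By symmetry it suffices to treat $y_i=\theta u_i$. We have
\begin{equation}\label{yjump}
\Delta y_i=\Delta_1+\Delta_2\,,\qquad\Delta_1=2\theta\re\big(\kappa G_{ia}(GG^*)_{bi}\big)\,,\qquad\Delta_2=|\kappa|^2|G_{ia}|^2y_b\,.
\end{equation}
The term of $\cL u_i$ that is linear in $\Delta G$ is at most $2\|\Phi\|\|G\|u_i$. Together with (a), (d) and \eqref{kappa}, this gives
\begin{equation}\label{ydrift}
|\cL y_i+\iota_i|\lesssim\gamma^3N^{-1/2}\theta^{-2}y_i\,,\qquad\iota_i=\frac1{N-s}\sum_{(a,b)\in\cS}|G_{ia}|^2y_b\ge0\,.
\end{equation}
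Moreover, by \eqref{rowsG},
\begin{equation}\label{yqv}
\Av\Delta_1^2\le C\gamma^4N^{-1}\theta^{-3}y_i^2\,,\qquad\Av\Delta_2^2\le C\gamma\sum_a|G_{ia}|^4\le C\gamma\log^2N+\gamma^{-1}\theta^{-1}.
\end{equation}
The last bound has time integral $\lesssim\gamma$. Since $|\Delta_1|\le C\max(y_i,|G_{ia}|^2y_b)$, we also have
\[
|\Delta y_i|^k\le C_k\big(y_i^{k-2}\Delta_1^2+|G_{ia}|^{2k}y_b^k\big)\,.
\]
Let $f=N\gamma^{3k/4}+\sum_iy_i^k$. Apply \eqref{power}, \eqref{rowsG} and $y^{k-2}\le\gamma^{-3/2}(y^k+\gamma^{3k/4})$. Again $\cL f\le\alpha f$ with $\alpha$ negligible, so $\E f_{\mathfrak s}\lesssim N\gamma^{3k/4}$. This proves (b).

\emph{Step 3. Proof of (d).} Fix a large $k$. Put $\Lambda=\gamma^{7/2}\theta^{-3}$ and $x=\max(S_k^{1/k},N^{1/k}\Lambda)$. Then $S_{k-1}\le x^k/\Lambda$, and $S_l\le S_2x^{l-2}$ for $l\ge2$. We expand $\Delta S_k$ in $\Delta G$ and $\Delta G^*$.

The first-order terms, together with $\partial_sS_k$, contribute at most $2k\|\Phi\|\|G\|S_k=o(S_k/\theta)$ to $\cL S_k$.

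The terms with one $\Delta G$ and one $\Delta G^*$ sum to
\[
k|\kappa|^2\sum_{l=1}^k((GG^*)^l)_{bb}\,((G^*G)^{k+1-l})_{aa}\,.
\]
By \eqref{kappa}, the summands $l=1,k$ contribute at most $(2k+o(1))S_k/\theta$. The others contribute at most $C_kS_2S_{k-1}/N$, because $S_l$ is log-convex in $l$.

The remaining second-order terms are $\kappa^2((GG^*)^lG)_{ba}((GG^*)^{k-l}G)_{ba}$ with $1\le l<k$, and their conjugates. By Cauchy-Schwarz they contribute at most $C_kS_2x^{k-1}/N$. By (c), this bound and the previous one are at most $C_k\gamma^{-1/2}\theta^{-1}x^k$.

For the higher orders write $\Delta G=\|\Delta G\|\,\b a\b b^*$ with unit vectors $\b a,\b b$. Let $\varrho^{2k-2}$ be the larger of $\b a^*(GG^*)^{k-1}\b a$ and $\b b^*(G^*G)^{k-1}\b b$. A term of order $j\ge3$ is a product of $j$ scalar products. By Cauchy-Schwarz and Jensen's inequality it is at most
\[
\|\Delta G\|^j\varrho^{2k-j}\le\delta\|\Delta G\|^2\varrho^{2k-2}+C_{k,\delta}\|\Delta G\|^{2k}
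\]
for any $\delta>0$. Here $\|\Delta G\|\le C\gamma/\theta$, and
\[
\|\Delta G\|^2\varrho^{2k-2}\le Cu_b((G^*G)^k)_{aa}+Cv_a((GG^*)^k)_{bb}\,,
\]
whose average is at most $CS_k/\theta$. Choosing $\delta$ small, we obtain
\[
\cL S_k\le(2k+1)\theta^{-1}S_k+\theta^{-1}N\Lambda^k\,.
\]
Thus $\cL(\theta^{3k}S_k)\le\theta^{-1}N\gamma^{7k/2}$ and $\E(\theta^{3k}S_k)_{\mathfrak s}\lesssim N\gamma^{7k/2}$. As $\|G\|^{2k}\le S_k$, this proves (d).

\emph{Step 4. Proof of (c).} With $J=GG^*G$, the expansion for $k=2$ reads
\begin{align*}
\Delta S_2={}&4\re\big(\kappa(GG^*J)_{ba}\big)+2|\kappa|^2\big(u_b((G^*G)^2)_{aa}+v_a((GG^*)^2)_{bb}\big)\\
&+2\re(\kappa^2J_{ba}^2)+4|\kappa|^2u_bv_a\re(\kappa J_{ba})+|\kappa|^4u_b^2v_a^2\,.
\end{align*}
By (b) and (d), all terms but the first are $\lesssim\gamma^6\theta^{-5}$. We also have
\[
\|J\|_2^2\le\gamma^7N\theta^{-7}\,,\qquad\frac1N\sum_{ab}\big(|G_{ba}|+\b 1((a,b)\in\cS)\big)\lesssim\sqrt{N/\theta}\,.
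\]
The second term of $\Delta S_2$ has average $4g(z,z)S_2$ to leading order, which cancels the derivative of $\theta^4$. With $\b y=(\theta u_a)_a$ and $\widetilde{\b y}=(\theta v_a)_a$ we find
\[
\cL(\theta^4S_2/N)=N^{-2}\|\b y\|^2\|\widetilde{\b y}\|^2+O(\gamma^9N^{-1/2}\theta^{-2})\,.
\]
The jumps of $\theta^4S_2/N$ are at most $N^{-1/5}$. Its quadratic variation has rate $\lesssim\gamma^{15}(N^{-2}\theta^{-5}+N^{-1}\theta^{-2})$. By Freedman's inequality, with very high probability,
\begin{equation}\label{S2}
\frac{\theta^4S_2}N=|z|^4+\int_0^s\frac{\|\b y\|^2\|\widetilde{\b y}\|^2}{N^2}\,\dd s'+O(N^{-\eps/2})\,.
\end{equation}
Since $\|\b y\|^2,\|\widetilde{\b y}\|^2\le2\gamma N$, the right-hand side is $\lesssim\gamma^2$. This proves (c).

\emph{Step 5. Proof of (a).} Here $\theta$ stands for $\min(\theta,\theta')$, and primes refer to $z'$. Write $g=g(z,z')$ and $g_*=(\bar zz'-s)^{-1}$. Then
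\begin{equation}\label{gjump}
N\Delta g=\kappa'(G'G^*G')_{ba}+\overline{\kappa(GG'^*G)_{ba}}+\bar\kappa\kappa'(G'G^*)_{bb}(G^*G')_{aa}\,.
\end{equation}
The first two terms, together with $\partial_sg$, contribute $\lesssim N^{-1}\|\Phi\|_2\,\gamma^4\theta^{-3}\sqrt{N/\theta}$ to $\cL g$. In the third term we insert
\[
\bar\kappa\kappa'=1+\overline{G_{ba}}+G'_{ba}+O(|G_{ba}|^2+|G'_{ba}|^2)\,.
\]
The constant gives $g^2$. We bound the linear terms by the operator norm, and the quadratic terms by the Hilbert-Schmidt norm. Inadmissible pairs are handled by $|\cS|\lesssim N$. The result is
\[
|\cL g-g^2|\lesssim\gamma^4N^{-1}\theta^{-4}\,.
\]
Since $\partial_sg_*=g_*^2$, this and (a) imply
\[
\big|g_*^2\,\cL\big((g-g_*)/g_*^2\big)\big|\le|g-g_*|^2+|\cL g-g^2|\lesssim\gamma^6N^{-1}\theta^{-4}.
\]
For $s'\le s$ we have $|g_*(s)/g_*(s')|\le\theta_{s'}/\theta_s$, because $|\bar zz'-s|\ge\theta_s$. So in $\theta_s^2(g-g_*)_s$, the increment at time $s'$ has weight at most $\theta_{s'}^2$.

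The drift therefore contributes $\lesssim\gamma^6N^{-1/2-\eps}$. The weighted martingale has jumps $\lesssim\gamma^3N^{-3/4}$. Its quadratic variation is
\[
\lesssim\int(\gamma^8N^{-2}\theta^{-3}+\gamma^4N^{-1})\,\dd s'\lesssim\gamma^4/N\,,
\]
where the first summand comes from the first two terms of \eqref{gjump}. Freedman's inequality, on a polynomial grid of times $s$, bounds the martingale by $\gamma^{5/2}N^{-1/2}$. This proves (a).
\end{proof}

\subsection{Determinants, singular values and overlaps}

\begin{lemma}\label{lemdet}
On $\Omega$, the following holds with very high probability for all $(z,s)\in\b D$ with $s\in\{s_0,d\}$.

(i) $\big|\log|\det(1-B_s/z)|\big|\le\gamma$.

(ii) $\sigma_k(G)\le C(N/k)^{3/4}$ for all $k\ge\gamma$.

(iii) The only eigenvalue of $A$ with $|\lambda|^2\ge d+t$ is $\lambda_1$. With $\psi=d^2G_{00}(d)$ evaluated at time $s=d$,
\[
\lambda_1-d=(1+O(\phi^{1/2}))(\psi-d)\,.
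\]
\end{lemma}

\begin{proof}
By a net argument it suffices to prove (i) and (ii) for fixed $z$.

(i) The log-determinant has jumps $\log|1-G_{ba}|=-\re G_{ba}+O(|G_{ba}|^2)$. Between jumps its derivative is $N^{-1}\re\sum_{ab}G_{ba}$. Hence its jumps are bounded, and its drift and quadratic variation rate are $\lesssim1/\theta$. Apply Freedman's inequality.

(ii) Let $W$ be an independent standard Gaussian matrix and $a^2=|z|^2N^{-1}\sqrt{k/N}$. We apply Lemma \ref{lemZ}(i) first conditionally on $B_s$, and then to $B_s+aW$. With Lemma \ref{lemZ}(ii), this gives
\[
\E\big[|\det(1-B_s/z)|^2\cZ(aG)\big]\le\E\big|\det\big(1-(B_s+aW)/z\big)\big|^2\le(N+1)\e^{k+1},
\]
where the left-hand side is restricted to the event that $G$ exists. Also $\cZ(aG)\ge k!\,(a\sigma_k(G))^{2k}$. By (i) and Markov's inequality, $k!\,(a\sigma_k(G))^{2k}\le\e^{5k}$ with very high probability. This is the claim.

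(iii) The spectral radius of a tame graph is at most $d\log^2N$. On $\b D$ we have
\[
\det(z-A)=\det(z-B_d)(1-dG_{00})\,,\qquad G_{00}=1/z+O(\phi)\,.
\]
By Rouch\'e's theorem, $1-dG_{00}$ has exactly one zero there, and it lies within $\phi^{1/2}$ of $d$. In that disc, Cauchy's estimate gives $\partial_zG_{00}=-d^{-2}(1+O(\phi^{1/2}))$. The formula follows from $G_{00}(\lambda_1)=1/d$.
\end{proof}

For $|w|=1$, let $\mathcal D_w$ be the disc with center $w\sqrt d$ and radius $t/(8\sqrt d)$. On the concentric disc of twice this radius, $t/2\le\theta\le2t$ at time $s_0$.

\begin{lemma}\label{lemoverlap}
Fix $w\ne w'$ on the unit circle. With probability at least $1-N^{-1/5}$, at time $s_0$,
\[
\|G(z)^*G(z')\|\le N^{11/8}\qquad\text{for all }z\in\mathcal D_w,\ z'\in\mathcal D_{w'}\,.
\]
\end{lemma}

\begin{proof}
Fix $z,z'$ in the doubled discs and stop the flow as in Proposition \ref{propflow}. For $Y=G^*G'$ we have
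\[
\Delta Y=\bar\kappa\,G^*\b e_b\b e_a^*Y+\kappa'\,Y\b e_a\b e_b^*G'+\bar\kappa\kappa'Y_{aa}\,G^*\b e_b\b e_b^*G'.
\]
By \eqref{kappa}, the squared Hilbert-Schmidt norms of the first two terms have total average at most $(1+\gamma^{-1})(\theta^{-1}+\theta'^{-1})\|Y\|_2^2$. Their scalar product is $\kappa\kappa'(GY)_{ba}(G'Y^*)_{ba}$, whose average is at most $CN^{-1}\|G\|\|G'\|\|Y\|_2^2$. The squared norm of the third term has average at most $C\gamma^4N\theta^{-4}$.

Next,
\[
\cL Y=G^*\Phi^*Y+Y\Phi'G'+g(z,z')Y+G^*QG'
\]
with $Q$ diagonal. Here
\[
|Q_{bb}|\le\frac{C\gamma}{N\theta}\sum_a\big(|G_{ba}|+|G'_{ba}|+\b 1((a,b)\in\cS)+d/N\big)\,,
\]
so that $\|Q\|_2\lesssim\gamma\theta^{-3/2}$. Therefore
\[
\|G^*QG'\|_2\le\|G\|\|Q\|_2\max_b(u'_b)^{1/2}\lesssim\gamma^4\theta^{-7/2}.
\]
Since $w\ne w'$, Proposition \ref{propflow}(a) bounds $|g(z,z')|$ by a negligible rate. Combine these bounds with $\cL\|Y\|_2^2=2\re\tr(Y^*\cL Y)+\Av\|\Delta Y\|_2^2$ and Young's inequality. For $f=\theta\theta'\|Y\|_2^2$ we obtain
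\[
\cL f\le\alpha f+\gamma^{10}N\theta^{-2}
\]
with $\alpha$ negligible.

By \eqref{gron}, the expectation of $\|Y\|_2^2$ at time $s_0$, restricted to $\Omega$ and the event of Proposition \ref{propflow}, is $\lesssim\gamma^{10}Nt^{-3}$. In particular it is at most $N^{5/2}$. As $Y$ is holomorphic in $(\bar z,z')$, we conclude by \eqref{submean} in each variable and Markov's inequality.
\end{proof}

\subsection{The position and the scale of the edge}
Put $\chi_N=\sqrt{N_d}\,(\lambda_1-d)/(2d)$.

\begin{proposition}\label{propsharp}
Fix $|w|=1$, and let $z=w\sqrt d$ and $s=s_0$. With probability at least $1-N^{-\eps/4}$,
\begin{equation}\label{sharp}
t^2\Big(g(z,z)-\frac1t\Big)=\lambda_1-d+O(N^{-1/2-\eps/4})\,,\qquad\frac{t^4S_2}N=\frac{d^3}{d-1}+O(N^{-\eps/4})\,.
\end{equation}
For $0\le x\le\log N$ we have $\P(|\chi_N|\ge x+1)\le2\e^{-x^2/4}+N^{-\eps/4}$. If $d$ is fixed then $\chi_N\to\mathcal N(0,\frac1{4d})$ in distribution. If $d\to\infty$ then $\chi_N\to0$ in probability.
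\end{proposition}

\begin{proof}
Hats refer to the spectral parameter $d$, so that $\widehat G=G(d)$ and $\widehat\theta=d^2-s\ge\tau$. We stop the flow as in Proposition \ref{propflow} for the points $z$ and $d$. We also stop it if the tree property of Lemma \ref{lemtame} fails. The idea is that $\b y$ and $\widetilde{\b y}$ are close to the approximate Perron vectors
\[
\b h=d\sqrt N\,\widehat G\b e\,,\qquad\widetilde{\b h}=d\sqrt N\,\widehat G^*\b e\,.
\]
Until Step 4 we take $s\le s_0$, and we only treat $\b y$, the other case being symmetric.

\emph{Step 1.} We claim that
\begin{equation}\label{hadamard}
\sum_{ab}\big(|G_{ab}|^2-\widehat G_{ab}\big)^2\lesssim\gamma^4\phi N/\theta\,.
\end{equation}
First, (e) and \eqref{Trows} give $\sum_{ab}(|G_{ab}|^2-|T_{ab}|^2)^2\lesssim\phi N/\theta$. Second, $|T_{ab}|^2=\widehat T_{ab}$ whenever the exploration from $a$ is a tree, and the other rows contribute $\lesssim\sqrt N$. Third,
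\[
\widehat G-\widehat T=d^{-L}\widehat GA_s^L-s\,\widehat G\b e\b e^*\widehat T\,.
\]
Tameness gives $d^{-2L}\|A_s^L\|_2^2\lesssim Nd^{-3L/4}\lesssim N\phi$, and $\|\widehat T\|\lesssim N^{1/800}$ by Schur's test. Since $\|\widehat G\|\le C\gamma^2$, the claim follows.

\emph{Step 2.} Let $\b\xi=\b y-\b h$, which vanishes at $s=0$. We have $\sum_{i\ge1}\iota_i\lesssim\gamma^2/\theta$ in \eqref{ydrift}, and $\cL\b h=\widehat G\widehat\Phi\b h$. Hence $\|\cL\b\xi\|\lesssim\gamma^4\theta^{-2}$. By \eqref{yjump}, for $i\ge1$,
\[
\Delta\xi_i=\Delta_1+\big(|\kappa|^2|G_{ia}|^2-\widehat\kappa\widehat G_{ia}\big)y_b+\widehat\kappa\widehat G_{ia}\xi_b\,.
\]
Use \eqref{yqv} for the first term. For the second use \eqref{hadamard}, $|\kappa|^2=1+O(|G_{ba}|)$ and $\widehat\kappa=1+O(|\widehat G_{ba}|)$. We get
\[
\cL\|\b\xi\|^2\le\big(C\widehat\theta^{-1}+\gamma^{-1}\theta^{-1}\big)\|\b\xi\|^2+\gamma^{10}(\theta^{-3}+\phi N/\theta)\,.
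\]
The rate in the first bracket is negligible. By \eqref{gron}, we have $\|\b\xi\|^2\le N^{1-\eps}$ for all $s\le s_0$, except with probability $\lesssim\gamma^{10}N^{-\eps}$.

\emph{Step 3.} We have $\|\b h\|^2=d^2N\widehat v_0$, and $\widehat\theta\,\widehat v_0=1$ at $s=0$. By (e), $|\widehat G_{b0}|\le\phi$ for all $b\ge1$. So the column versions of \eqref{ydrift} and \eqref{yqv} show that $\widehat\theta\,\widehat v_0$ has drift and quadratic variation rate at most $\phi$. By Doob's inequality it stays within $N^{-\eps}$ of $1$, except with probability $N^{-\eps}$. Together with Step 2, this gives
\begin{equation}\label{ynorm}
\frac{\|\b y\|^2}N=\frac{d^2}{d^2-s}+O(N^{-\eps/3})\,,
\end{equation}
and the same for $\widetilde{\b y}$. We now also stop the flow if \eqref{ynorm} or the bound of Step 2 fails. Since
\[
\int_0^d\frac{d^4}{(d^2-s)^2}\,\dd s=\frac{d^2}{d-1}\,,
\]
the second formula in \eqref{sharp} follows from \eqref{S2}.

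\emph{Step 4.} Let $\mathsf M$ be the martingale part of $\theta^2(g(z,z)-1/\theta)$. By Step 5 of the previous proof, the two differ by $\lesssim\gamma^6N^{-1/2-\eps}$. The jumps of $\mathsf M$ are $N^{-1}|\kappa|^2y_b\widetilde y_a$, plus terms with quadratic variation $\lesssim\gamma^8N^{-1-2\eps}$.

The process $\psi_s=d^2\widehat G_{00}$ starts at $d$. Its jumps are $N^{-1}\widehat\kappa\,h_b\widetilde h_a$ and its drift is $N^{-1}\widetilde{\b h}^*\widehat\Phi\b h$. By \eqref{Phi}, (b) and (d) we have $|\widetilde{\b y}^*\widehat\Phi\b y|\lesssim\gamma^4$. By Step 2, the drift of $\psi$ is therefore $\lesssim\gamma N^{-1/2-\eps/2}$.

Step 2 also shows that the difference between $\mathsf M$ and the martingale part of $\psi$ has quadratic variation $\lesssim\gamma^8N^{-1-\eps}$. On $[s_0,d]$ the process $\psi$ has total drift $\lesssim\gamma tN^{-1/2}$ and quadratic variation $\lesssim\gamma^2t/N$. By Doob's inequality,
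\[
\psi_d-d=\mathsf M_{s_0}+O(N^{-1/2-\eps/3})
\]
except with probability $\lesssim\gamma^8N^{-\eps/3}$. Lemma \ref{lemdet}(iii) now gives the first formula in \eqref{sharp}.

Finally, by \eqref{ynorm}, the martingale $\sqrt{N_d}\,\mathsf M/(2d)$ has quadratic variation at most $\frac{1+o(1)}{4d}$, with equality if it is not stopped. Its jumps are at most $N^{-1/5}$. The claims on $\chi_N$ follow from Freedman's inequality and the martingale central limit theorem.
\end{proof}

\section{The Gaussian model}\label{sec4}

In this section we couple the zeros of $\det(1-K(\zeta)W)$ with Ginibre eigenvalues. Let $W$ be an $N\times N$ standard Gaussian matrix over $\F$. Let $n$ be an integer with $N^{c}\le n\le N$ for some fixed $c>0$, and let $\eta>0$ be small. Let $K\in\F^{N\times N}$, and let
\[
K(\zeta)=\mu K+E(\zeta)\,,\qquad\mu=1-\zeta/\sqrt n\,,\qquad E(0)=0\,,
\]
be deterministic and holomorphic on $|\zeta|\le\log n$. We assume
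\begin{equation}\label{hyp}
\begin{gathered}
\|K\|_2=1\,,\qquad\big|n\|K\|_4^4-1\big|\le n^{-1/10},\qquad\|K\|\le n^{-1/2+\eta},\\
\|E(\zeta)\|_2\le n^{-1/2+\eta},\qquad\|E(\zeta)\|+|\tr K^*E(\zeta)|\le n^{-1+\eta}.
\end{gathered}
\end{equation}
In particular $\|K(\zeta)\|_2^2=|\mu|^2+O(n^{-1+2\eta})$. Put
\[
D(\zeta)=\det(1-K(\zeta)W)\,,\qquad D^{\rm Gin}(\zeta)=\det(1-\mu W^{\rm Gin})\,,
\]
where $W^{\rm Gin}$ is an $n\times n$ Ginibre matrix over $\F$ with entries of variance $1/n$.

For holomorphic $f,f'$, write $f\sim_{R,r}f'$ if the following holds. Outside finitely many open discs of total radius at most $rR$, neither function vanishes on $|\zeta|\le2R$, and $f/f'$ has a continuous logarithm there. Suppose that $r\le1/5$. By the argument principle, $f$ and $f'$ then have equally many zeros in each component of the union of the discs that meets $|\zeta|\le R$. So the zeros in $|\zeta|\le R$ of each function are matched with zeros of the other, at distance at most $2rR$.

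\begin{proposition}\label{propgauss}
For every $r\in(0,1/10)$ and all sufficiently small $\eta>0$, there is a coupling of $W$ and $W^{\rm Gin}$ with the following property. For each $1\le R\le\sqrt{\eta\log n}$, with probability at least $1-Cn^{-\eta}$,
\[
D\sim_{R,r}D^{\rm Gin}\qquad\text{and}\qquad|D(0)|\ge n^{-4}.
\]
\end{proposition}

\subsection{Subcritical determinants}

\begin{lemma}\label{lemsub}
Let $Q\in\C^{N\times N}$ satisfy $\frac12\le\|Q\|_2^2\le1-\frac12n^{-1/2+\eta}$ and $\|Q\|_4^4\le C/n$. Let $W_s$ be a standard matrix Brownian motion over $\F$. With very high probability, $Q_s=(1-QW_s)^{-1}Q$ exists and satisfies $\|Q_s\|_2\le n$ for all $s\in[0,1]$. Moreover $|\det(1-QW_1)|\ge n^{-3}$ with probability at least $1-1/n$.
\end{lemma}

\begin{proof}
By It\^o's formula, $\dd Q_s=Q_s\,\dd W_s\,Q_s+\b 1(\F=\R)\,Q_sQ_s^TQ_s\,\dd s$. Put $a=\|Q_s\|_2^2$ and $b=\|Q_s\|_4^4$, so that $b\le a^2$. Using $\tr(Q_sQ_s^*)^k\le b^{k/2}$ for $k\ge2$, we find
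\[
\dd a=(a^2+O(b))\,\dd s+\dd\mathsf M\,,\qquad\dd b=(4ab+O(b^{3/2}))\,\dd s+\dd\mathsf M'.
\]
The martingales have quadratic variation rates $O(b^{3/2})$ and $O(b^{5/2})$.

Let $\vartheta=\|Q\|_2^{-2}-s$, so that $\vartheta\ge\frac12n^{-1/2+\eta}$. Stop when $|1/a-\vartheta|=\vartheta/\log^2n$ or $\vartheta^4b=n^{-1+\eta/2}$. Before that time, $1/a-\vartheta$ has total drift and quadratic variation at most
\[
C\int\frac b{a^2}\le Cn^{-3\eta/2}\vartheta\,,\qquad C\int\frac{b^{3/2}}{a^4}\le Cn^{-9\eta/4}\vartheta^2.
\]
The process $\log(\vartheta^4b)$ has total drift at most $\int(4|a-1/\vartheta|+Cb^{1/2})=o(1)$. Its quadratic variation is at most $C\int b^{1/2}\le Cn^{-3\eta/4}$. By Freedman's inequality, applied on each dyadic range of $\vartheta$, with very high probability we do not stop before time $1$. Since $(1-QW_s)^{-1}=1+Q_sW_s$, this proves the first claim.

The process $\log|\det(1-QW_s)|$ has drift at most $a/2$ in absolute value and quadratic variation rate at most $a$. As $\int_0^1a\le\log n$, the second claim follows from Freedman's inequality.
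\end{proof}

\subsection{Proof of Proposition \ref{propgauss}}
Put $m=\lceil n^{1/2+\eta}\rceil$. Constants $C$ in exponents are absolute, constants $C_r$ depend only on $r$, and $\eta$ is small in terms of them.

\emph{Step 1. The Hessenberg corner.} Let $\b g_0$ be an independent standard Gaussian vector, and let $\b v_1=K\b g_0/\|K\b g_0\|$. For $1\le k\le m$ put $\b g_k=W\b v_k$, and define $\b v_{k+1}$ by the Gram-Schmidt procedure:
\[
K\b g_k=\sum_{j\le k}H_{jk}\b v_j+\beta_k\b v_{k+1}\,,\qquad\beta_k>0\,.
\]
This is possible almost surely, since $K$ has rank at least $n^{1-2\eta}$. Let $\mathcal F_k$ be generated by $\b g_0,\dots,\b g_k$. The $\b v_k$ are orthonormal and predictable, so the $\b g_k$ are independent standard Gaussian vectors.

Write $V=(\b v_1,\dots,\b v_m)$, $P=VV^*$ and $\mathsf G=(\b g_1,\dots,\b g_m)$. Then $WP=\mathsf GV^*$, and $H=V^*K\mathsf G$ is a Hessenberg matrix with subdiagonal $\beta_1,\dots,\beta_{m-1}$. Given $\mathcal F_m$, the matrix $W(1-P)$ is standard Gaussian on the complement of the range of $P$.

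Let $\mathsf G_+=(\b g_0,\mathsf G)$. By Lemma \ref{lemtools}(iii), $\mathsf G_+^*K^*K\mathsf G_+=I+O(n^{-1/5})$ in operator norm. Hence $V=K\mathsf G_+\mathsf C$ for a matrix $\mathsf C$ with $\mathsf C^*\mathsf C=I+O(n^{-1/5})$. Apply the same lemma to $(K^*K)^2$, $K^*E$ and $E^*E$, on a net of values of $\zeta$. With very high probability, for $|\zeta|\le100R$,
\begin{equation}\label{corner}
\|nV^*KK^*V-I\|\le Cn^{-1/10},\qquad\|V^*E\mathsf G\|\le n^{-3/4+3\eta},\qquad\|E\mathsf G\|\le2n^{-1/2+\eta}.
\end{equation}

Let $\Sigma_k$ be the upper left $k\times k$ block of $V^*KK^*V$. It is $\mathcal F_{k-1}$-measurable, and $(H_{jk})_{j\le k}=\Sigma_k^{1/2}\b\xi_k$, where $\b\xi_k\in\F^k$ is standard Gaussian and independent of $\mathcal F_{k-1}$. We have $\beta_k^2=\|K\b g_k\|^2-\b\xi_k^*\Sigma_k\b\xi_k$. So \eqref{corner} and concentration give, with very high probability,
\[
\max_{k\le m}\Big|\sum_{l\le k}(\log\beta_l^2+l/n)\Big|\le n^{-1/10+3\eta}.
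\]
Conjugate $H$ by the diagonal matrix with entries $\prod_{l<k}\beta_l\e^{l/2n}=1+o(1)$. The subdiagonal becomes deterministic, with entries $\e^{-k/2n}$. The upper part of column $k$ becomes $n^{-1/2}\Gamma_k\b\xi_k$, where $\Gamma_k$ is $\mathcal F_{k-1}$-measurable and $\|\Gamma_k-I\|\le n^{-1/11}$ with very high probability. If this bound fails, we redefine $\Gamma_k=I$.

For $\sigma\in\C$, let $H^\sigma$ be the Hessenberg matrix with subdiagonal $\e^{-k/2n}$ and upper columns
\[
n^{-1/2}\big(I+\sigma(\Gamma_k-I)\big)\b\xi_k\,.
\]
Let $p_k(\zeta)$ and $q_k(\zeta)$ be the leading $k\times k$ minors of $1-\mu H^1$ and $1-\mu H^0$. With very high probability $p_m=\det(1-\mu H)$, whereas $q_m$ depends on the $\b\xi_k$ alone.

The Ginibre case is the instance $N=n$, $K=n^{-1/2}I$, $E=0$ of \eqref{hyp}. We couple the two models so that they have the same vectors $\b\xi_k$. It then suffices to prove $D\sim_{R,r}q_m$, with discs that depend only on $q_m$, and $|D(0)|\ge n^{-4}$.

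\emph{Step 2. Upper bounds.} Let $|\zeta|\le100R$ and $|\sigma|\le n^{1/11}$. We claim that each leading minor and each cofactor of $1-\mu H^\sigma$ has second moment at most $n^{C\eta}$.

Such a determinant is a polynomial in the upper entries, and it is affine in each column. Take conditional expectations one column at a time, starting from the last. Since $\|I+\sigma(\Gamma_k-I)\|\le2$, the second moment is at most the sum over all monomials of $|\text{coefficient}|^2(4/n)^{\text{degree}}$. Each monomial arises from only one permutation, because a minor of a bidiagonal matrix has at most one nonzero term.

A cycle of such a permutation either uses an entry of the identity matrix, or occupies an interval $[j,k]$. In the second case it uses the upper entry $(j,k)$ and the subdiagonal between $j$ and $k$, and it contributes $4\omega_{jk}$, where
\[
\omega_{jk}=\frac{|\mu|^2}n\prod_{l=j}^{k-1}|\mu|^2\e^{-l/n}.
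\]
We have $|\mu|^2\e^{-l/n}\le\e^{\delta_l}\e^{-(\sqrt n+l)/2n}$ with $\delta_l=(CR/\sqrt n-l/2n)_+$, and $\sum_l\delta_l\le CR^2$. The intervals are disjoint, so the factors $\e^{\delta_l}$ cost at most $\e^{CR^2}$ in total. After their removal, the sum over the intervals with left endpoint $j$ is at most $C/(\sqrt n+j)$. For a leading minor we thus get the bound
\[
\e^{CR^2}\prod_{j\le m}\Big(1+\frac C{\sqrt n+j}\Big)\le n^{C\eta}.
\]

In a cofactor, the permutation also contains one self-avoiding path with prescribed endpoints. It consists of descending runs along the subdiagonal, joined by upper entries. The runs occupy disjoint intervals and are visited in increasing order. Each intermediate run has the same weight as a cycle, which only changes the constant $C$ in the product. The first and last runs each have one prescribed endpoint and together use one upper entry. They contribute at most $C\sqrt n\cdot\sqrt n/n$. A path with a single run contributes at most $1$. This proves the claim.

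By \eqref{schwarz}, \eqref{submean} and Markov's inequality, the following holds on $|\zeta|\le12R$ with probability at least $1-Cn^{-\eta}$:
\begin{equation}\label{upper}
|q_m|\le n^{C\eta},\quad|p_m-q_m|\le n^{-1/12},\quad\|\operatorname{adj}(1-\mu H)\|_2\le n^{1/2+C\eta},\quad\max_k|p_k|\le n\,.
\end{equation}

\emph{Step 3. A lower bound at $\zeta=0$.} Expansion along the last column gives
\begin{equation}\label{recur}
q_k=q_{k-1}-\sum_{j\le k}\mu^{k-j+1}H^0_{jk}\Big(\prod_{l=j}^{k-1}\e^{-l/2n}\Big)q_{j-1}\,,\qquad q_0=1\,,
\end{equation}
and likewise for $p_k$ with $H^1$. Take $\zeta=0$. Then $q_k-q_{k-1}$ is conditionally a centered Gaussian over $\F$, with variance $\sum_{j\le k}\omega_{jk}|q_{j-1}|^2$. Put
\[
c_j=\sum_{k=j}^m\omega_{jk}\le\frac C{\sqrt n+j}\,,\qquad\Lambda_k=\sum_{l=k+1}^m\sum_{j\le k+1}\omega_{jl}|q_{j-1}|^2.
\]
So $\Lambda_k$ is obtained from $\Lambda_{k-1}$ by subtracting the variance of step $k$ and adding $c_{k+1}|q_k|^2$. Also $\Lambda_0=c_1$ and $\Lambda_m=0$.

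Let $\Psi(x,\Lambda)=\E|x+\sqrt\Lambda\,\xi|^{-1/2}$, with $\xi$ standard Gaussian over $\F$. On $|x|^2+\Lambda=1$ this function is positive and continuously differentiable, including at $\Lambda=0$. By homogeneity, $|\partial_\Lambda\log\Psi|\le C/(|x|^2+\Lambda)$. Hence $\Psi(x,\Lambda+c|x|^2)\le\e^{Cc}\Psi(x,\Lambda)$. Since Gaussian variances add,
\[
\E[\Psi(q_k,\Lambda_k)\,|\,\mathcal F_{k-1}]\le\e^{Cc_{k+1}}\Psi(q_{k-1},\Lambda_{k-1})\,.
\]
Thus $\E|q_m(0)|^{-1/2}\le n^{C\eta}$, and $|q_m(0)|\ge n^{-C\eta}$ with probability at least $1-n^{-\eta}$.

We work on this event and on \eqref{upper}. By Lemma \ref{lemtools}(i), for a suitable $C_r$ the set
\[
\mathcal G=\{|\zeta|\le2R:\ |q_m(\zeta)|\ge n^{-C_r\eta}\}
\]
contains $0$ and covers $|\zeta|\le2R$ up to discs of total radius $rR$. It remains to show that $D/q_m$ has a continuous logarithm on $\mathcal G$, and to bound $|D(0)|$.

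\emph{Step 4. The inverse of the corner.} On $\mathcal G$, \eqref{upper} gives $p_m/q_m=1+o(1)$ and
\begin{equation}\label{inverse}
\|(1-\mu H)^{-1}\|_2\le n^{1/2+C_r\eta}.
\end{equation}
For the last row we need the sharper bound
\begin{equation}\label{lastrow}
\|\b e_m^*(1-\mu H)^{-1}\|^2\le Cn/m\qquad\text{on }\mathcal G\,.
\end{equation}
By Cramer's rule, the left-hand side is at most $Cn\sum_j\omega_{jm}|p_{j-1}/p_m|^2$. For $k\ge m/2$ we have $\omega_{jk}\le\frac2n\e^{-(k-j)m/5n}$. Put $\ell=\lceil n^{1+\eta/4}/m\rceil$, so that the terms with $k-j\ge\ell$ are smaller than any power of $1/n$. Let
\[
\mathsf P_J=\max\{|p_k|:\ m-J\ell\le k\le m\}\,.
\]
It suffices to show that $\mathsf P_1\le3|p_m|$.

By \eqref{recur}, $p_k$ is a martingale with conditionally Gaussian increments. For fixed $J$, their total conditional variance over the last $J\ell$ steps is at most
\[
CJ(\ell/m)\mathsf P_{J+1}^2+n^{-10}\le CJn^{-7\eta/4}\mathsf P_{J+1}^2+n^{-10}.
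\]
Apply the Gaussian tail bound for martingales on each dyadic range of this variance, and on a net of values of $\zeta$. With very high probability we get
\[
\mathsf P_J\le|p_m|+n^{-\eta/2}\mathsf P_{J+1}+n^{-4}.
\]
Iterate this $\lceil4/\eta\rceil$ times and use $\max_k|p_k|\le n$. This gives $\mathsf P_1\le2|p_m|+2/n\le3|p_m|$ on $\mathcal G$, which proves \eqref{lastrow}.

\emph{Step 5. The rest of the matrix is subcritical.} Put $M=1-\mu H-V^*E\mathsf G$. By \eqref{corner} and \eqref{inverse}, on $\mathcal G$ we have $M=(1+Z)(1-\mu H)$ with $\|Z\|=o(1)$. So $\det M/q_m$ has a continuous logarithm on $\mathcal G$, and $M^{-1}$ also satisfies \eqref{inverse} and \eqref{lastrow}.

Splitting $W=WP+W(1-P)$ gives
\[
D=\det M\cdot\det(1-QW')\,,\qquad Q=(1-P)\big(1-K(\zeta)WP\big)^{-1}K(\zeta)\,.
\]
Here $W'$ is $W(1-P)$ completed by independent Gaussians on the range of $P$. It is a standard Gaussian matrix independent of $\mathcal F_m$.

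Since $(1-P)K\mathsf G=\beta_m\b v_{m+1}\b e_m^*$, we have $Q=Q_0+Q_1+Q_2$ with
\[
Q_0=(1-P)K(\zeta)\,,\quad Q_1=(1-P)E\mathsf GM^{-1}V^*K(\zeta)\,,\quad Q_2=\mu\beta_m\b v_{m+1}\b e_m^*M^{-1}V^*K(\zeta)\,.
\]
By \eqref{corner}, $\|V^*K(\zeta)\|\le Cn^{-1/2}$ and
\[
\|Q_0\|_2^2=\|K(\zeta)\|_2^2-\|V^*K(\zeta)\|_2^2=1-(1+o(1))\,m/n\,.
\]
By \eqref{inverse} and \eqref{lastrow},
\[
\|Q_1\|_2\le n^{-1/2+C_r\eta},\qquad\|Q_2\|_2^2\le C/m=o(m/n)\,.
\]
The ranks of $Q_1$ and $Q_2$ are at most $m$ and $1$. Therefore
\[
|\tr Q_0^*(Q_1+Q_2)|\le\|Q_0\|\big(\sqrt m\|Q_1\|_2+\|Q_2\|_2\big)\le n^{-3/4+C_r\eta}.
\]
It follows that $\|Q\|_2^2=1-(1+o(1))m/n$ and $\|Q\|_4\le Cn^{-1/4}$ on $\mathcal G$.

Condition on $\mathcal F_m$, realize $W'$ as a Brownian motion $W'_s$ at time $1$, and apply Lemma \ref{lemsub} on an $N^{-20}$-net of $\mathcal G$. The bounds of that lemma and the Lipschitz constant of $Q$ on $\mathcal G$ are at most $N^5$. So with very high probability $\det(1-Q(\zeta)W'_s)\ne0$ for all $(\zeta,s)\in\mathcal G\times[0,1]$. This homotopy from the constant $1$ provides a continuous logarithm of $\det(1-QW')$ on $\mathcal G$. Hence $D\sim_{R,r}q_m$.

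Finally $E(0)=0$, so $\det M=p_m$ at $\zeta=0$. By Step 3 and Lemma \ref{lemsub}, $|D(0)|\ge n^{-C\eta-3}\ge n^{-4}$ with the required probability. \qed

\section{Edge universality}\label{sec5}

We now verify \eqref{hyp} for the Green function at time $s_0$, and replace the remaining edges by Gaussian matrices. Fix distinct $w_1,\dots,w_k$ in the closed upper half of the unit circle. This is enough, since the spectrum of $A$ is symmetric under conjugation. Let $\F_j=\R$ if $w_j=\pm1$, and $\F_j=\C$ otherwise.

The parameters are chosen in the following order. Fix $r\in(0,1/10)$ and $\nu=10^{-3}$. Take $\eta$ as in Proposition \ref{propgauss}, then $\eps$ small depending on $r$, and then $\eps_0=\eps\eta/1000$. Let $n$ be an even integer with
\[
|n-t^2N_d/d^2|\le1\,,
\]
so that $n=N^{2\eps-o(1)}$. Put $R_*=\sqrt{\eta\log n}$. In this section $G$ is evaluated at time $s_0$.

\subsection{Reduction to a determinant}
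The matrix $A$ is the entrywise maximum of $A_{s_0}$ and an independent Bernoulli matrix of mean $p'=t/(N-s_0)$. The two share an edge with probability $\lesssim t$. Otherwise
\[
A=B_{s_0}+d'\b e\b e^*+\sqrt\varsigma\,X\,,\qquad d'=s_0+Np',\qquad\varsigma=p'(1-p')\,.
\]
Here $X$ is independent of $A_{s_0}$ and has independent centered entries of variance $1$, with $\E|X_{ab}|^3\le\varsigma^{-1/2}$. Note that $N\varsigma=t(1+O(d/N))$.

\begin{lemma}\label{lemhyp}
With probability at least $1-CN^{-\eps/4}$, there are points $z_j\in w_j\R_+$, determined by $A_{s_0}$, such that $|z_j|^2=\lambda_1+O(N^{-1/2-\eps/4})$ and
\[
K_j(\zeta)=\sqrt\varsigma\,G\big(z_j(1+\zeta/\sqrt{N_d})\big)
\]
satisfies \eqref{hyp} with $K=K_j(0)\in\F_j^{N\times N}$.
\end{lemma}

\begin{proof}
Put $\Theta(z,z')=g(z,z')-(\bar zz'-s_0)^{-1}$. It is holomorphic in $(\bar z,z')$, and it is $O(\gamma^3N^{-1/2}t^{-2})$ on $\mathcal D_{w_j}^2$. We have $\varsigma\|G(z)\|_2^2=N\varsigma(1/\theta+\Theta(z,z))$. By the intermediate value theorem, this equals $1$ at some point $z_j$ of the ray, within $\gamma^4N^{-1/2}$ of $w_j\sqrt d$. Cauchy's estimate for $\Theta$ then gives
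\[
|z_j|^2=d+t^2\Theta(w_j\sqrt d,w_j\sqrt d)+O(\gamma^8N^{-1/2-\eps})\,.
\]
So the claim on $|z_j|^2$ follows from \eqref{sharp}.

Cauchy's estimate in the norm $\|\cdot\|_4$, with Proposition \ref{propflow}(c), transfers the second formula of \eqref{sharp} to $z_j$. This gives $n\|K\|_4^4=1+O(N^{-\eps/4})$.

The points $z_j(1+\zeta/\sqrt{N_d})$ lie in $\mathcal D_{w_j}$ for $|\zeta|\le\sqrt n/20$. On that disc $\|K_j(\zeta)\|_2\le C$ and $\|K_j(\zeta)\|\le C\gamma^2n^{-1/2}$. Cauchy's estimate yields the bounds on $\|E\|_2$ and $\|E\|$.

Finally $\tr K^*K_j(\zeta)=N\varsigma\,g\big(z_j,z_j(1+\zeta/\sqrt{N_d})\big)$. As $\zeta$ moves from $0$ to a point with $|\zeta|\le\log n$, the contribution of $\Theta$ changes by $\lesssim\gamma^3/n$. The explicit part changes by
\[
-\frac{d\,\zeta}{t\sqrt{N_d}}+O(\gamma^5/n)=-\frac\zeta{\sqrt n}+O(\gamma^5/n)\,.
\]
Hence $|\tr K^*E|\le n^{-1+\eta}$.
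\end{proof}

Call $A_{s_0}$ \emph{good} if the $K_j$ satisfy \eqref{hyp} and the time-$s_0$ conclusions of Proposition \ref{propflow}, Lemma \ref{lemdet}(ii) and Lemma \ref{lemoverlap} hold. The last of these is required for all distinct pairs among the $w_j$ and $\bar w_j$. The matrix $A_{s_0}$ is good with probability at least $1-CN^{-\eps/4}$.

For good $A_{s_0}$ we have $|1-d'G_{00}|\ge c$ on $\mathcal D_{w_j}$, since $d\ge1+\tau$. Hence $z-B_{s_0}-d'\b e\b e^*$ is invertible there, with inverse
\[
G+\frac{d'\,G\b e\b e^*G}{1-d'G_{00}}\,.
\]
Let $\widetilde K_j(\zeta)$ be $\sqrt\varsigma$ times this inverse at $z=z_j(1+\zeta/\sqrt{N_d})$. Proposition \ref{propflow}(b) gives $\|\widetilde K_j-K_j\|_2\le N^{-1/5}$. In $|\zeta|\le\log n$, the points $\sqrt{N_d}(\lambda_i/z_j-1)$ are exactly the zeros of
\[
\widetilde D_j(\zeta)=\det(1-\widetilde K_j(\zeta)X)\,.
\]

\subsection{Gaussian replacement}

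\begin{proposition}\label{propreplace}
Condition on a good $A_{s_0}$. One can couple $X$ with independent standard Gaussian matrices $W_j$ over $\F_j$ such that the following holds with probability at least $1-C/n$. For all $j$ and all $|\zeta|\le12R_*$, the function $D_j(\zeta)=\det(1-K_j(\zeta)W_j)$ satisfies
\[
|D_j(\zeta)|\le n^2,\qquad|\widetilde D_j(\zeta)-D_j(\zeta)|\le N^{-\nu/400}.
\]
\end{proposition}

\begin{proof}
Lemma \ref{lemZ}(iii) shows that
\begin{equation}\label{Zbound}
\cZ(Q)\le n\qquad\text{whenever }\|Q-K_j(\zeta)\|_2\le C/n\text{ and }|\zeta|\le100R_*\,.
\end{equation}
By \eqref{submean}, $|D_j|$ and $|\widetilde D_j|$ are at most $n^2$ on $|\zeta|\le24R_*$ with probability $1-O(1/n)$. Their derivatives are then $O(n^2)$ on $|\zeta|\le12R_*$. As $\eps$ is small, it suffices to prove $|\widetilde D_j-D_j|\le3N^{-\nu/20}$ on an $N^{-\nu/300}$-net. The nets for all $j$ have at most $N^{\nu/100}$ points in total.

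\emph{Step 1. Truncation.} At each point of the net, let $K^\flat=U\Sigma V^*$ be the part of $K_j(\zeta)$ with singular values at least $N^{-\nu}$. Its rank is at most $2N^{2\nu}$. By Lemma \ref{lemdet}(ii),
\[
\|K_j(\zeta)-K^\flat\|_2^2\le N^\nu N^{-2\nu}+CN^\eps\sum_{l>N^\nu}l^{-3/2}\le N^{-2\nu/5}.
\]
Apply \eqref{schwarz} and \eqref{Zbound} along the complex lines through $K^\flat$ and $K_j$, and through $K^\flat$ and $\widetilde K_j$. Replacing $K_j$ or $\widetilde K_j$ by $K^\flat$ changes $D_j$ or $\widetilde D_j$ by at most $Cn^{3/2}N^{-\nu/5}$ in $L^2$. With probability $1-O(N^{-\nu/10})$, the change is at most $N^{-\nu/20}$ at all points of the net. It remains to compare $\det(1-\Sigma V^*XU)$ with $\det(1-\Sigma V^*W_jU)$.

\emph{Step 2. Coupling.} Let $\b Y$ be the real vector listing the real and imaginary parts of all entries of $V^*XU$, over all $j$ and all points of the net. Its dimension is at most $N^{5\nu}$. Let $\b Y'$ be the corresponding vector for $V^*W_jU$.

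By Proposition \ref{propflow}(b), every entry of $U$ and $V$ has squared modulus at most
\[
N^{2\nu}\varsigma\max_a(u_a+v_a)\le N^{-1+3\nu}.
\]
So $\b Y$ is a sum of $N^2$ independent centered vectors, whose third moments sum to at most
\[
N^2\varsigma^{-1/2}\big(N^{5\nu/2}N^{-1+3\nu}\big)^3\le N^{-1/4+17\nu}.
\]
By Lemma \ref{lemtools}(ii), with probability $1-O(N^{-1/20})$ it lies within $3N^{-1/20}$ of a Gaussian vector with the same covariance.

We compare this covariance with that of $\b Y'$. For unit vectors $\b u,\b v,\b u',\b v'$,
\[
\E(\b v^*X\b u)\overline{(\b v'^*X\b u')}=(\b v^*\b v')(\b u'^*\b u)\,,\qquad
\E(\b v^*X\b u)(\b v'^*X\b u')=(\b v^*\overline{\b v'})(\b u'^T\b u)\,.
\]
Let $\b u$ and $\b u'$ be columns of the matrices $U$ for the indices $j$ and $j'$. Note that $\overline{\b u'}$ is a singular vector of $G$ at the conjugate point. By Lemma \ref{lemoverlap}, $|\b u'^*\b u|$ is at most $\varsigma N^{11/8+2\nu}\le N^{-1/9}$ unless $j=j'$. The same bound holds for $|\b u'^T\b u|$ unless $j=j'$ and $w_j=\pm1$. In the excepted cases the covariances of $\b Y$ and $\b Y'$ agree exactly, and in the other cases those of $\b Y'$ vanish.

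Thus the two covariance matrices $\mathcal C$ and $\mathcal C'$ differ by $O(N^{-1/9})$ in each entry. By the Powers-St{\o}rmer inequality,
\[
\|\mathcal C^{1/2}-\mathcal C'^{1/2}\|_2^2\le\tr|\mathcal C-\mathcal C'|\le CN^{10\nu-1/9}.
\]
So we can couple $X$ and the $W_j$ such that $\|\b Y-\b Y'\|\le2N^{-1/25}$ with probability $1-O(N^{-1/60})$.

\emph{Step 3. Continuity of the determinant.} At a point of the net, expand in the minors of a perturbation $h$:
\[
\det\big(1-\Sigma(V^*W_jU+h)\big)=\sum_{|I|=|J|}C_{IJ}\det h_{IJ}\,,\qquad\Upsilon=\sum_{|I|=|J|}|I|!\,n^{-|I|}|C_{IJ}|^2.
\]
Take $h=n^{-1/2}V^*W''U$, with $W''$ an independent complex standard Gaussian matrix. Lemma \ref{lemZ}(i) and \eqref{Zbound} give
\[
\E\Upsilon=\cZ\big(\sqrt{1+1/n}\,K^\flat\big)\le n\,.
\]
So $\Upsilon\le N^{1/50}$ at all points of the net with probability $1-O(N^{-1/60})$. For arbitrary $h$, Cauchy-Schwarz bounds the square of the sum over $I\ne\emptyset$ by $\Upsilon\sum_{l\ge1}(n\|h\|_2^2)^l$. For $h=V^*(X-W_j)U$, that sum over $I\neq\emptyset$ is therefore at most $N^{-1/50}$. This finishes the proof.
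\end{proof}

We combine Propositions \ref{propgauss} and \ref{propreplace}. Conditionally on a good $A_{s_0}$, we couple each $W_j$ with an $n\times n$ Ginibre matrix over $\F_j$. If $A_{s_0}$ is not good, we choose these matrices independently of everything else. They are then independent of each other and of $A_{s_0}$.

Let $1\le R\le R_*$, where $R$ may depend on $A_{s_0}$. We have $|D_j|\le n^2$ and $|D_j(0)|\ge n^{-4}$. By Lemma \ref{lemtools}(i), $|D_j|\ge n^{-4C_r}$ on $|\zeta|\le2R$, outside discs of total radius $rR$. We choose $\eps$ so small that $n^{-4C_r}\ge2N^{-\nu/400}$. Then $|\widetilde D_j/D_j-1|\le1/2$ outside these discs. Consequently, for some $c>0$, with probability at least $1-N^{-c}$,
\begin{equation}\label{final}
\widetilde D_j\sim_{R,2r}D_j^{\rm Gin}\qquad\text{for all }j\,.
\end{equation}

\subsection{Proof of Theorem \ref{thm2}}
The zeros of $D_j^{\rm Gin}$ are the points $\sqrt n(1-1/\mu_i)$, where $\mu_i$ are the eigenvalues of the $j$th Ginibre matrix. As $n\to\infty$ they converge to $\Xi^{\F_j}$. By \eqref{final}, with probability tending to one they are matched in $|\zeta|\le R$ with the points $\sqrt{N_d}(\lambda_i/z_j-1)$, up to distance $4rR$.

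By Lemma \ref{lemhyp}, $z_j=w_j\sqrt{\lambda_1}\,(1+o(N^{-1/2}))$. For each fixed $R$ we may take $r$ arbitrarily small. This proves the joint convergence of the point processes.

Next, $\sqrt{N_d}(\sqrt{\lambda_1/d}-1)=\chi_N+o(1)$ in probability, and Proposition \ref{propsharp} gives its limit. Up to $o(1)$, the variable $\chi_N$ equals
\[
\chi'_N=\sqrt{N_d}\,(|z_1|^2-d)/(2d)\,,
\]
which is determined by $A_{s_0}$. It is therefore asymptotically independent of the Ginibre matrices. \qed

\subsection{Proof of Theorem \ref{thm1}}
The argument just given applies whenever $1+\tau\le d=N^{o(1)}$. If $d\to\infty$, then $N_d/N\to1$ and $\chi_N\to0$. Hence the processes $\{\sqrt N(\bar w\widetilde\lambda_i-1)\}$ converge jointly in distribution to $\Xi_w$.

To pass to correlation functions we need uniform integrability. Fix $R_0$, and let $\mathcal N$ be the number of $i$ with $|\widetilde\lambda_i-w_j|\le R_0/\sqrt N$. We show that $\E\mathcal N^l$ is bounded for each fixed $l$.

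First, for each fixed $\eps'>0$ we have $\mathcal N\le N^{4\eps'}$ with very high probability. To see this, apply Section \ref{sec3} with a small $\eps'$ in place of $\eps$, and put $t'=N^{-1/2+\eps'}$ and $z'=w_j\sqrt{d+t'}$. Since $d\to\infty$, the event $\Omega$ has very high probability. Lemma \ref{lemdet}(i) and $|1-dG_{00}(z')|\ge c$ give $\log|\det(1-A/z')|\ge-N^{\eps'}$.

For the upper bound write
\[
\det(1-A/z)=(1-d/z)\det\big(1-(z-d\,\b e\b e^*)^{-1}B_d\big)\,.
\]
For $|z-z'|\le8t'/\sqrt d$, the inverse has $N-1$ singular values $1/|z|$, and one that is at most $C/|z|$. By Lemma \ref{lemZ}, $\E|\det(1-A/z)|^2\le\exp(CN^{2\eps'})$ there. By \eqref{submean}, with very high probability $\log|\det(1-A/z)|\le N^{3\eps'}$ on $|z-z'|\le4t'/\sqrt d$. Jensen's formula proves the claim.

It follows that events of probability $N^{-c}$ contribute $o(1)$ to $\E\mathcal N^l$. By Proposition \ref{propsharp}, we may therefore assume $|\chi'_N|\le R_*/2$, and apply \eqref{final} with $R=2R_0+|\chi'_N|+1$. Then $\mathcal N$ is at most the number of zeros of $D_j^{\rm Gin}$ in $|\zeta|\le2R$.

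The microscopic correlation functions of the complex Ginibre ensemble are uniformly bounded, and so are those of the real one in even dimension \cite[Lemma 11]{TV}. So this number has conditional $l$th moment at most $C_lR^{2l}$. The tail bound in Proposition \ref{propsharp} now gives $\E\mathcal N^l=O(1)$.

Thus the correlation measures converge to those of the family $(w\,\Xi_w)$, which are the measures $\mathrm p_{\b w}$. (This identification, including the independence at different points, also follows by applying both our result and \cite{He} to $d=N^{\tau_N}$ with $\tau_N\to0$ sufficiently slowly.) \qed

\subsection{Proof of Theorem \ref{thm3}}
We may assume $\eps\le10^{-4}$. The upper bound follows from Lemmas \ref{lemtame} and \ref{lemdet}(iii).

For the lower bound, take a non-real $w$. We have shown that $\{\sqrt{N_d}(\lambda_i/(w\sqrt{\lambda_1})-1)\}$ converges in distribution to $\Xi^\C$, which is almost surely non-empty. The sequence $\chi_N$ is tight. So with probability tending to one, some $\widetilde\lambda_i$ with $i\ge2$ lies within $N^{-1/2+\eps}$ of $w$. \qed

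\end{document}
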